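\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lip}{\mathrm{Lip}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
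\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Global equidistribution of Hodge loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tayou and Tholozan showed that the intersections of a period image with an equidistributed sequence of locally homogeneous subvarieties are equidistributed, on compact sets, with respect to the pull-push form. For Noether--Lefschetz loci in weight $2$, they conjectured that the total number of intersection points on a quasi-projective base has the same asymptotic behaviour. We prove this conjecture for all Hodge numbers and all ranks, including for a prescribed intersection matrix. We also prove the corresponding statement for every Shimura variety and every type of special subvariety.

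Both results follow from an inequality valid for an arbitrary finite union of closed orbits, whose error term is a power of the distance from these orbits to the Haar measure. We deduce asymptotic formulas for degrees of Hodge loci and for intersections of Hecke translates.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge locus of a variation of Hodge structure over a variety $S$ is obtained by intersecting the period image of $S$ with projections of closed orbits in an arithmetic quotient $\Gamma\backslash G$. When these orbits equidistribute, the main theorem of Tayou and Tholozan \cite[Theorem 1.1]{TT} counts the intersection points in any relatively compact part of $S$. Most families of geometric origin have a non-compact base, and this leaves the following question.

\begin{question}
Can a positive proportion of the intersection points escape to the boundary of $S$? If not, how fast does their normalized total number converge?
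\end{question}

Our setting is the following. Let $G$ be the identity component of the real points of a semi-simple $\Q$-group, $\Gamma\subset G$ an arithmetic lattice and $K\subset G$ a compact subgroup such that $\D=G/K$ has an invariant complex structure. Let $H\subset G$ be a reductive subgroup, put $L=H\cap K$, and suppose that $\D_H=H/L$ is a complex submanifold of codimension $d\geq1$. We consider two cases.
\begin{enumerate}
\item[(A)] $\D$ is a Hermitian symmetric domain and $\D_H$ is totally geodesic.
\item[(B)] $\D$ is a component of the period domain of weight $2$ and Hodge numbers $(q,p,q)$ of a lattice $(V_\Z,B)$ of signature $(p,2q)$. The group $G$ is $\SO(V_\R)^0$, the lattice $\Gamma$ preserves $V_\Z$, and $H$ is the stabilizer of a real $r$-plane in $V^{1,1}$. Here $d=rq$.
\end{enumerate}
Fix compatible invariant measures on $G$, $H$ and $G/H$. Let $\theta=\pi_*p^*\omega_{G/H}$ be the \emph{pull-push form} of \cite{TT}, where $p$ and $\pi$ are the projections from $G/L$ to $G/H$ and to $\D$. It is a closed invariant $(d,d)$-form on $\D$.

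Let $\cO$ be a non-empty finite union of closed $H$-orbits of finite volume in $\Gamma\backslash G$. The orbits may carry positive multiplicities, which are understood in all sums and integrals. We put $a(\cO)=\Vol(\cO)/\Vol(\Gamma\backslash G)$ and define the \emph{discrepancy}
\[
\Delta(\cO)=\sup_{\|F\|_{\Lip}\leq1}\left|\frac1{\Vol(\cO)}\int_{\cO}F-\frac1{\Vol(\Gamma\backslash G)}\int_{\Gamma\backslash G}F\right|.
\]
Here $\|F\|_{\Lip}$ is the sum of $\sup|F|$ and of the Lipschitz constant of $F$ for a left-invariant Riemannian metric. We have $\Delta(\cO)\leq2$, and a sequence $(\cO_n)$ is equidistributed if and only if $\Delta(\cO_n)\to0$.

Let $S$ be a smooth quasi-projective variety of dimension $d$. Let $\Phi:\widetilde S\to\D$ be a period map, that is, a horizontal holomorphic map which is equivariant for a homomorphism $\pi_1(S)\to\Gamma$. The union $\cO$ corresponds to a discrete $\Gamma$-invariant set $\Xi\subset G/H$, and each $v=gH$ defines a submanifold $\D_v=g\D_H$. The \emph{intersection measure} on $S$ is
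\[
\mu_{S,\cO}=\sum_{(s,v)}m(s,v)\,\delta_s .
\]
The sum runs over the $\pi_1(S)$-orbits of pairs $(s,v)\in\widetilde S\times\Xi$ such that $s$ is an isolated point of $\Phi^{-1}(\D_v)$, and $m(s,v)$ is the multiplicity of this point. We write $\mu^{\rm tr}_{S,\cO}$ for the part of the sum coming from transverse points. Lipschitz norms on $S$ refer to a metric of Poincar\'e type (see \S\ref{ss:poincare}).

\begin{theorem}\label{main}
In cases {\rm(A)} and {\rm(B)}, there are constants $C,\kappa>0$, independent of $\cO$, such that for every $\cO$ and every bounded Lipschitz function $f$ on $S$,
\[
\left|\frac{\mu_{S,\cO}(f)}{a(\cO)}-\int_Sf\,\Phi^*\theta\right|\leq C\,\|f\|_{\Lip}\,\Delta(\cO)^\kappa .
\]
The same estimate holds for $\mu^{\rm tr}_{S,\cO}$.
\end{theorem}

The theorem of \cite{TT} gives convergence, without a rate, for functions with compact support. Here we may take $f=1$. Thus no mass escapes along an equidistributed sequence, and the total number of intersection points divided by $a(\cO_n)$ tends to $\int_S\Phi^*\theta$. With no assumption of equidistribution, we get the B\'ezout inequality $\mu_{S,\cO}(1)\ll\Vol(\cO)$.

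Any polynomial rate of equidistribution now gives a power saving in the global count. For example, let $\Gamma$ be a congruence subgroup, and let $H$ be connected and semi-simple without compact factor, with finite centralizer and maximal Lie algebra. A single closed orbit then satisfies $\Delta(\cO)\ll\Vol(\cO)^{-\delta}$ for some $\delta>0$, by \cite{EMV}.

\begin{remark}
Cases (A) and (B) contain all the examples in which the pull-push form is computed in \cite{TT}. One would like to have Theorem~\ref{main} for every Mumford--Tate domain, and we do not prove this. For simple groups of level at least $3$ there are no transverse intersections \cite{BKU}. The main cases left open are the other pairs of level $2$, such as those of unitary or exceptional type. What is missing there is an analogue of Proposition~\ref{p:count}.
\end{remark}

\subsection{Applications}

\subsubsection{Refined Noether--Lefschetz loci}
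Let $\mathbb V$ be a polarized integral variation of Hodge structure of weight $2$ and Hodge numbers $(q,p,q)$ over a smooth quasi-projective variety $S$ of dimension $rq\geq1$, with $r<p$. Let $M$ be a positive definite integral matrix of size $r$. We denote by $N(M)$ the number of tuples $(s,v_1,\dots,v_r)$ with the following properties: the $v_i$ are Hodge classes at $s$ with intersection matrix $M$, they span a primitive sublattice, and $s$ is isolated in the locus where they all remain Hodge classes. Let $\cO_M$ be the corresponding union of orbits, in which each plane is counted once for each tuple spanning it.

\begin{theorem}\label{t:NL}
Let $(M_n)$ be a sequence of such matrices, primitively represented by $V_\Z$, whose minima on $\Z^r\setminus\{0\}$ tend to infinity. Then
\[
\frac{N(M_n)}{a(\cO_{M_n})}\underset{n\to\infty}{\longrightarrow}c_0\int_Sc_q(\mathcal F^2\mathcal V)^r,
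\]
where $c_0>0$ depends only on $G$, $H$ and their measures. If $q\geq2$, then moreover $N(M)\ll(\det M)^{(p+2q-r-1)/2}$ for all $M$.
\end{theorem}

Theorem~\ref{main} applies equally to any other equidistributed way of ordering the sublattices. It therefore proves the conjecture of \cite[Remark 1.13]{TT}, which asserts that one may take $\Omega=S$ in \cite[Theorems 1.6 and 1.7]{TT}.

\subsubsection{Degrees of Hodge loci}
Suppose now that $S\subset\mathbb P^k$ has dimension $d+e$ with $e\geq0$. Let $\deg_S(\cO)$ be the sum of the degrees of the components of codimension $d$ of the locus defined by $\cO$, counted with the same convention on multiplicities as above.

\begin{corollary}\label{c:degree}
In cases {\rm(A)} and {\rm(B)}, if $(\cO_n)$ is equidistributed, then
\[
\frac{\deg_S(\cO_n)}{a(\cO_n)}\underset{n\to\infty}{\longrightarrow}\int_S\Phi^*\theta\wedge\omega_{FS}^e .
\]
\end{corollary}

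\subsubsection{Intersections of Hecke translates}
Let $X=\Gamma\backslash\D$ be a connected Shimura variety, with $\Gamma$ torsion-free. Let $S_1,S_2\subset X$ be smooth locally closed algebraic subvarieties of complementary dimensions. Choose a basis $(\gamma_i)$ of the invariant forms of degree $2\dim S_1$, and let $(\gamma_i^\vee)$ be the invariant forms dual to it for integration over $X$. For a Hecke correspondence $T$, let $\|T\|_0$ be the norm of $T/\deg T$ on the functions of mean zero in $L^2(\Gamma\backslash G)$.

\begin{corollary}\label{c:hecke}
The number of isolated intersection points of $T$ with $S_1\times S_2$ is
\[
\deg T\cdot\Big(\sum_i\int_{S_1}\gamma_i\int_{S_2}\gamma_i^\vee+O\big(\|T\|_0^\kappa\big)\Big).
\]
\end{corollary}

For congruence subgroups of $\Sp_{2g}(\Q)$, for instance, $\|T\|_0$ decays like a power of $\deg T$ \cite{COU}. The corollary should be compared with \cite[Theorem 1.22]{TT}, which counts in compact subsets and assumes $X=\mathcal A_g$ and $\dim S_1\leq2$.

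\subsection{Related work}
The global asymptotic was known for $q=r=1$, where $S$ is a curve, by Tayou \cite{Ta}. That case is governed by the modularity of special divisors, whose behaviour at the boundary has been described by Engel--Greer--Tayou \cite{EGT} and Garc\'ia \cite{Ga}.

In higher codimension, the closest results are the degree bounds of Urbanik \cite{Ur}. Consider surfaces in $\mathbb P^3$ and classes of norm $u\nu^2$ with $u$ fixed, and put $m=p+2q$. He obtains an upper bound of order $\nu^{m+2q-2}$ and, for odd $\nu$, a lower bound of order $\nu^{m-2}$. For the components of expected codimension, our results show that the second exponent is the correct one, and they allow $u$ to vary. Baldi--Binyamini--Daw--Urbanik \cite{BBDU} prove a polynomial lower bound for intersections with Hecke translates of a special subvariety of $\mathcal A_g$. These two papers count reduced loci. Like \cite{TT}, we count a point once for each branch through it.

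Several ideas in the proofs have antecedents. Bounding isolated intersections by a total mass minus a residual mass is familiar from complex dynamics \cite{DNT}. Self-dual vectors in Siegel sets are studied in \cite{BGST} and \cite{Ur}. The majorization of theta series by Eisenstein series goes back to Siegel and Weil \cite{We}. Proposition~\ref{p:count} can be viewed as an unsigned counterpart of the extension of theta forms to the Borel--Serre boundary by Funke--Millson \cite{FM}.

\subsection{Organization of the paper}
Section~\ref{s:lower} proves a quantitative lower bound and reduces Theorem~\ref{main} to an upper bound for the total mass. Section~\ref{s:shimura} proves this bound in case (A), by completing $S$ to a complete intersection of automorphic forms. No such forms are available in case (B), which occupies the next two sections. Section~\ref{s:count} counts sublattices of a given isometry class in the cusp, and Section~\ref{s:weight2} combines this count with asymptotic Hodge theory and a Monge--Amp\`ere argument. The applications are derived in Section~\ref{s:appl}.

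\section{Intersection measures and a lower bound}\label{s:lower}

In this section we fix notation and prove half of Theorem~\ref{main}. Implied constants never depend on $\cO$. The letters $c$ and $\kappa$ denote positive constants which may change from line to line. We abbreviate $a=a(\cO)$ and $\Delta=\Delta(\cO)$, and normalize $dd^c=\frac i{2\pi}\partial\bar\partial$. We fix a smooth function $\eta:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.

\subsection{Orbits and the pull-push form}
Let $dv$ be the invariant measure on $G/H$. For a holomorphic map $\Phi$ from a $d$-dimensional manifold $U$ to $\D$, the definition of $\theta$ and the area formula give
\begin{equation}\label{e:crofton}
\int_Uf\,\Phi^*\theta=\int_{G/H}\sum_sf(s)\,dv,
\end{equation}
where $s$ runs over the points at which $\Phi$ meets $\D_v$ transversally. In particular, $\theta$ is non-negative on complex $d$-planes.

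Write $\|g\|$ for the matrix norm in a faithful rational representation of $G$.

\begin{lemma}\label{l:transfer}
Let $\psi$ be a Lipschitz function supported in a fixed compact subset of $G/H$. For all $g\in G$,
\[
\Big|\frac1a\sum_{v\in\Xi}\psi(g^{-1}v)-\int_{G/H}\psi\,dv\Big|\ll\|g\|^c\,\|\psi\|_{\Lip}\,\Delta .
\]
\end{lemma}

\begin{proof}
Choose $\beta\in C_c^\infty(G)$ with $\int_H\beta(xh)\,dh=1$ whenever $xH$ lies in the given compact set. Put
\[
F(x)=\sum_{\gamma\in\Gamma}\psi(g^{-1}\gamma xH)\,\beta(g^{-1}\gamma x).
\]
Unfolding gives $\int_\cO F=\sum_{v\in\Xi}\psi(g^{-1}v)$ and $\int_{\Gamma\backslash G}F=\int\psi\,dv$. If $\gamma$ and $\gamma'$ both contribute to $F(x)$, then $\|\gamma'\gamma^{-1}\|\ll\|g\|^c$. So there are $O(\|g\|^c)$ non-zero terms, and $\|F\|_{\Lip}\ll\|g\|^c\|\psi\|_{\Lip}$.
\end{proof}

The discrepancy enters the proof of Theorem~\ref{main} only through this lemma. Neither $\Xi$ nor $a$ changes when $\Gamma$ is replaced by a subgroup of finite index. After a finite \'etale cover of $S$, we may therefore assume that $\Gamma$ is neat. We also assume that $S$ is connected. For every invariant form $\beta$ on $\D$ of degree $\dim_\R\D_H$, we then have
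\begin{equation}\label{e:volume}
\int_{\cO/L}\beta=a\int_{\Gamma\backslash\D}\theta\wedge\beta .
\end{equation}
Indeed, if $\beta$ restricts to $b$ times the volume form of $H/L$, the two integrals are $b\Vol(\cO/L)$ and $b\Vol(\Gamma\backslash G/L)$.

\subsection{Metrics of Poincar\'e type}\label{ss:poincare}
In this subsection $S$ may have any dimension. Choose a smooth projective compactification whose boundary is a simple normal crossing divisor. Let $\sigma_j$ be sections defining its components, with smooth norms $\|\sigma_j\|^2\leq e^{-1}$. Put
\[
h=\prod_j\big(-\log\|\sigma_j\|^2\big)\geq1,\qquad\omega_P=\omega_0-dd^c\log h,
\]
where $\omega_0$ is a large K\"ahler form on the compactification. In each boundary chart, $\omega_P$ is comparable to a product of Poincar\'e metrics. A form on $S$ is \emph{bounded} if it is bounded for $\omega_P$. Period maps are Lipschitz for $\omega_P$ by the distance decreasing property \cite[\S3]{Sc}, so invariant forms pull back to bounded forms.

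The function $h^{1/2}$ is integrable, whence $\Vol\{h\geq Y\}\ll Y^{-1/2}$. The cut-off function $\chi_Y=1-\eta(h/2Y)$ equals $1$ on $\{h\leq Y\}$ and is supported in the compact set $\{h\leq2Y\}$. The forms $d\chi_Y$ and $dd^c\chi_Y$ are bounded uniformly in $Y$, because $d\log h$ and $dd^c\log h$ are bounded.

\begin{lemma}\label{l:stokes}
Let $\Theta$ be a closed bounded form of bidegree $(\dim S-1,\dim S-1)$, and let $w$ be a smooth function with $|w|\ll1+\log h$. Then $\int_S\chi_Y\,dd^cw\wedge\Theta\to0$ as $Y\to\infty$.
\end{lemma}

\begin{proof}
The integral equals $\int_Sw\,dd^c\chi_Y\wedge\Theta$, which is $O(Y^{-1/2}\log Y)$.
\end{proof}

\subsection{The lower bound}
The following is a quantitative form of the first step in the proof of \cite[Theorem 1.1]{TT}.

\begin{proposition}\label{p:lower}
If $0\leq f\leq1$ and $\|f\|_{\Lip}\leq2$, then
\[
\frac1a\,\mu^{\rm tr}_{S,\cO}(f)\geq\int_Sf\,\Phi^*\theta-O(\Delta^\kappa).
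\]
\end{proposition}

\begin{proof}
Let $Y\geq2$ and $0<\delta<1$. The variety $S$ is covered by \'etale maps from a fixed polydisc, which extend to a larger polydisc and along which $\omega_P$ is uniformly comparable to the Euclidean metric. The injectivity radius on $\{h\leq2Y\}$ is $\gg1/Y$. We can therefore write $\chi_Yf$ as a sum of $O(Y^c)$ functions $\beta\geq0$ with $\|\beta\|_{\Lip}\ll Y^c$, the support of each of which lifts injectively to one of these polydiscs. On that polydisc, a lift of the period map has the form $g\Phi_0$, where $\|g\|\ll Y^c$ and $\Phi_0$ takes values in a fixed compact set. By Cauchy's estimates, the derivatives of $\Phi_0$ of any given order are uniformly bounded.

The manifold $I=\{(s,v):\Phi_0(s)\in\D_v\}$ is a bundle over the polydisc with compact fibre $K/L$. It has the same dimension as $G/H$, and the projection $I\to G/H$ has uniformly bounded derivatives. Let $J$ be the absolute value of its Jacobian, and put
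\[
\psi(v)=\sum_{(s,v)\in I}\beta(s)\,\eta\big(J(s,v)/\delta\big).
\]
Around a point where $J\geq\delta/2$, the projection is injective on a ball of radius $\gg\delta$, and its inverse is $O(1/\delta)$-Lipschitz. The sum thus has $O(\delta^{-c})$ terms, and $\|\psi\|_{\Lip}\ll(Y/\delta)^c$. By \eqref{e:crofton}, $\int\psi\,dv\geq\int\beta\,\Phi^*\theta-O(\delta)$. Lemma~\ref{l:transfer} now gives
\[
\frac1a\,\mu^{\rm tr}_{S,\cO}(\beta)\geq\frac1a\sum_{v\in\Xi}\psi(g^{-1}v)\geq\int_S\beta\,\Phi^*\theta-O\big(\delta+(Y/\delta)^c\Delta\big).
\]
After summing over $\beta$, the total error is $O(Y^{-1/2}+Y^c\delta+(Y/\delta)^c\Delta)$. Take $\delta=Y^{-c-1}$, and take for $Y$ a constant times a small negative power of $\Delta$.
\end{proof}

\begin{corollary}\label{c:reduction}
Theorem~\ref{main} follows from the inequality
\begin{equation}\label{e:upper}
\frac1a\,\mu_{S,\cO}(1)\leq\int_S\Phi^*\theta+O(\Delta^\kappa).
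\end{equation}
\end{corollary}

\begin{proof}
By linearity we may take $f$ as in Proposition~\ref{p:lower}, with Lipschitz constant at most $1$. Apply that proposition to $f$ and to $1-f$, and use $\mu^{\rm tr}(f)\leq\mu(f)\leq\mu(1)-\mu^{\rm tr}(1-f)$.
\end{proof}

\section{Shimura varieties}\label{s:shimura}

We prove \eqref{e:upper} in case (A). The idea is to find a second variety which forms a complete intersection together with $S$. B\'ezout's inequality bounds the sum of the two counts, so a lower bound for one of them is an upper bound for the other.

\subsection{Divisors of automorphic forms}
Let $X=\Gamma\backslash\D$ and let $X^*$ be its Baily--Borel compactification. The map $S\to X$ is algebraic \cite{Bo}. The components of $\cO/L$ are arithmetic quotients of $\D_H$, so they too are quasi-projective and map algebraically to $X$ \cite{BB,Bo}.

Choose an embedding $S\subset\mathbb P^k$. It makes $S$ a locally closed subvariety of $\cX=X\times\mathbb P^k$. Let $S^*$ be its closure in $\cX^*=X^*\times\mathbb P^k$. A power of $K_X\boxtimes\mathcal O(1)$ extends to a very ample line bundle $\cL$ on $\cX^*$, and we take the power so large that $\mathcal I_{S^*}\otimes\cL$ is globally generated. Over $\cX$, give $\cL$ the product of the invariant metric and the Fubini--Study metric. Its Chern form $\Omega$ is K\"ahler. By \cite[Theorem 3.1 and Proposition 3.4]{Mu}, this metric has at most logarithmic singularities on a toroidal compactification. Hence, if $(s_i)$ is a basis of $H^0(\cX^*,\cL)$, then
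\begin{equation}\label{e:mumford}
\Big|\log\sum\|s_i\|^2\Big|\ll1+\log h
\end{equation}
on any smooth quasi-projective variety mapping to $\cX$, compactified so that the map extends to the toroidal compactification.

\begin{lemma}\label{l:divisor}
Let $W\to\cX$ be a morphism from an irreducible quasi-projective variety.
\begin{enumerate}
\item Let $\Theta$ be a closed $(e,e)$-form on $\cX$, bounded for $\Omega$ and non-negative on complex $e$-planes. Suppose that $j=\dim W-e\geq1$. If $g\in H^0(\cX^*,\cL)$ is not identically zero on $W$, then
\[
\int_{\operatorname{div}(g|_W)}\Theta\wedge\Omega^{j-1}\leq\int_W\Theta\wedge\Omega^j<\infty .
\]
\item If $W$ is a closed subvariety of $\cX$, then $\int_W\Omega^{\dim W}$ is the $\cL$-degree of its closure in $\cX^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $W$ by a resolution of singularities. The forms $\Omega$ and $\Theta$ are then bounded on $W$.

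For (1), put $w=\log(\|g\|^2+\epsilon)$. The form $\Omega+dd^cw$ is semi-positive. By \eqref{e:mumford}, Lemma~\ref{l:stokes} and Fatou's lemma,
\[
\int_W(\Omega+dd^cw)\wedge\Theta\wedge\Omega^{j-1}\leq\int_W\Theta\wedge\Omega^j .
\]
As $\epsilon\to0$, the form $\Omega+dd^cw$ converges weakly to the current of integration on $\operatorname{div}(g|_W)$. The claim follows, since the mass of positive measures is lower semi-continuous.

For (2), put $w=\log\sum\|s_i\|^2$. Then $\Omega'=\Omega+dd^cw$ is the Fubini--Study form of the embedding defined by $\cL$. Lemma~\ref{l:stokes}, with $\Theta=\sum_i\Omega^i\wedge\Omega'^{\,\dim W-1-i}$, shows that $W$ has the same volume for $\Omega$ and for $\Omega'$.
\end{proof}

\subsection{Completing $S$ to a complete intersection}
Put $n=\dim\cX-d$.

\begin{proposition}\label{p:link}
Let $x\in S$. There are sections $g_1,\dots,g_n$ of $\cL$ whose zero scheme $W\subset\cX$ is generically reduced of pure dimension $d$, coincides with $S$ near $x$, and satisfies
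\[
\int_W\theta=\int_\cX\theta\wedge\Omega^n .
\]
\end{proposition}

\begin{proof}
Take general sections of $\mathcal I_{S^*}\otimes\cL$. Their differentials span the conormal space of $S$ at $x$. By Bertini's theorem, $W$ is smooth of dimension $d$ outside $S^*$. For $j\leq n$, the zero set of $g_1,\dots,g_j$ in $\cX^*$ has pure dimension $n+d-j$. Its intersection with $\cX^*\setminus\cX$ has smaller dimension, because $\dim(S^*\setminus\cX)<d$. So it has no component in the boundary, and Lemma~\ref{l:divisor}(2) gives
\begin{equation}\label{e:deg}
\int_W\Omega^d=\int_\cX\Omega^{n+d}.
\end{equation}
By invariance, $C\Omega^d-\theta$ is non-negative on complex $d$-planes for $C$ large. Applying Lemma~\ref{l:divisor}(1) $n$ times, we obtain
\[
\int_W\theta\leq\int_\cX\theta\wedge\Omega^n,\qquad\int_W(C\Omega^d-\theta)\leq\int_\cX(C\Omega^d-\theta)\wedge\Omega^n .
\]
The sum of these inequalities is an equality by \eqref{e:deg}. So both are equalities.
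\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in case {\rm(A)}]
Fix $x$ and $W$ as in Proposition~\ref{p:link}. They do not depend on $\cO$. Let $U$ be the intersection of $S$ with the smooth locus of the scheme $W$, and let $U'$ be the union of the components of this smooth locus which do not meet $U$. Then $U$ is a Zariski neighbourhood of $x$ in $S$, and $U\sqcup U'$ is open and dense in $W$.

Consider the smooth $n$-dimensional variety $Z_0=(\cO/L)\times\mathbb P^k$ over $\cX$. Define $Z_j$ inductively as the divisor of $g_j$ on those components of the cycle $Z_{j-1}$ on which $g_j$ is not identically zero. By Lemma~\ref{l:divisor}(1), $\int_{Z_j}\Omega^{n-j}$ does not increase with $j$. Near an isolated common zero, the $g_j$ form a regular sequence. No component is discarded there, so this zero appears in $Z_n$ with its multiplicity. The scheme $(U\sqcup U')\times_X\cO/L$ is open in the zero scheme of the $g_j$ on $Z_0$. Using \eqref{e:volume} and Proposition~\ref{p:link}, we get
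\[
\mu_{U,\cO}(1)+\mu_{U',\cO}(1)\leq\int_{Z_0}\Omega^n=a\int_\cX\theta\wedge\Omega^n=a\int_U\theta+a\int_{U'}\theta .
\]
Proposition~\ref{p:lower}, applied to the components of $U'$, now gives \eqref{e:upper} for $U$.

Cover $S$ by finitely many such open sets $U_1,\dots,U_l$. The upper bound for $U_i$ and the lower bound for its dense open subset $U_i\cap U_1$ show that $\mu_{S,\cO}(U_i\setminus U_1)\ll a\Delta^\kappa$. Adding these estimates to the bound for $U_1$ proves \eqref{e:upper} for $S$.
\end{proof}

\section{Counting sublattices in the cusp}\label{s:count}

This section contains the arithmetic needed in case (B). Throughout, $(V_\Z,B)$ has signature $(p,2q)$ and rank $m=p+2q$, and we assume
\begin{equation}\label{e:range}
q\geq2,\qquad2r\leq p,\qquad\text{so that}\quad m\geq2r+4 .
\end{equation}

\subsection{Thin planes}
A \emph{Witt basis} of $V_\Q$ consists of $k$ mutually orthogonal hyperbolic pairs $(e_i,f_i)$ and an orthogonal basis $\varepsilon_1,\dots,\varepsilon_{m-2k}$ of their orthogonal complement, with $c_j=B(\varepsilon_j,\varepsilon_j)\in2\Z$. For $w=\sum b_ie_i+\sum x_j\varepsilon_j+\sum a_if_i$ and $\lambda\in\R_{>0}^k$, we put
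\[
\|w\|_\lambda^2=\sum\lambda_i^2b_i^2+\sum|c_j|x_j^2+\sum\lambda_i^{-2}a_i^2 .
\]
Then $|B(w,w')|\leq\|w\|_\lambda\|w'\|_\lambda$. We write $|w|$ for a fixed Euclidean norm and $E_i$ for the span of $e_1,\dots,e_i$. In this section, $\lambda_1\leq\dots\leq\lambda_k\leq\lambda_{k+1}=1$.

\begin{definition}
A positive definite $r$-plane $R\subset V_\R$ is \emph{$(\lambda,C)$-thin} if every $w\in R$ with $B(w,w)=1$ satisfies:
\begin{enumerate}
\item[(a)] $\|w\|_\lambda\leq C$;
\item[(b)] $|w|\leq C/\lambda_{i+1}$ whenever $w\in E_i^\perp$, for $0\leq i\leq k$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:count}
Fix a Witt basis and a constant $C$. Let $P$ be a positive definite integral lattice of rank $r$ and covolume $D$. The number of isometric embeddings $\phi:P\to V_\Z$ whose image spans a $(\lambda,C)$-thin plane is $O(D^{m-r-1})$, uniformly in $P$ and $\lambda$.
\end{proposition}

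Condition (a) alone would not suffice, since the number of embeddings in $E_k^\perp$ satisfying (a) is in general unbounded as $\lambda\to0$. Note also that nothing is assumed about the successive minima of $P$.

\subsection{An integral over symplectic lattices}
Identify $P$ and $P^\vee$ with $\Z^r$, with Gram matrices $M$ and $M^{-1}$. For $X\in\Sym_r(\R)$, consider
\[
\Lambda_X=\{(a,Xa+n):a\in P^\vee,\ n\in P\}\subset P_\R^\vee\oplus P_\R .
\]
This is the symplectic lattice attached to the point $X+iM^{-1}$ of the Siegel half-space. By Siegel's reduction theory \cite{Kl}, it has a symplectic basis $(z_t,z_t^*)$ such that
\[
\Big|\sum n_tz_t+n_t^*z_t^*\Big|\asymp\sum\mu_t|n_t|+\mu_t^{-1}|n_t^*|
\]
for some $\mu_1\leq\dots\leq\mu_r\leq1$, with constants depending only on $r$. Put $A(X)=\prod\mu_t^{-1}$. For $\lambda\leq1\leq\rho$ and fixed $C$, we have
\begin{equation}\label{e:balls}
\#\{z\in\Lambda_X:|z|\leq C\lambda\}\ll\prod_t\max\Big(1,\frac\lambda{\mu_t}\Big),\qquad\#\{z\in\Lambda_X:|z|\leq\rho\}\ll\rho^{2r}A(X).
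\end{equation}
Let $\rho(X)$ be the least $\rho\geq1$ such that the first components of the vectors of $\Lambda_X$ of length at most $\rho$ span $P_\R^\vee$.

\begin{lemma}\label{l:eisenstein}
For $s>r+1$, we have
\[
\int_{\Sym_r(\R/\Z)}A(X)^s\rho(X)^{-2rs}\,dX\ll D^{s-r-1}.
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho(X)$. Let $I$ be the span of the $z_t$ with $\mu_t<\epsilon/\rho$, where $\epsilon$ is a small constant. The vectors of length at most $\rho$ lie in the symplectic orthogonal $I^\perp$. So $I^\perp$ and the Lagrangian $P_\R$ span the whole space, which means that $I\cap P_\R=0$. In a symplectic space with a symplectic basis, every Lagrangian is transverse to some coordinate Lagrangian. Apply this to the image of $P_\R\cap I^\perp$ in $I^\perp/I$. We obtain a Lagrangian transverse to $P_\R$, spanned by the $z_t\in I$ and by one of $z_t,z_t^*$ for each other index $t$. Its intersection with $\Lambda_X$ has covolume $\ll\rho^{2r}/A(X)$.

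The primitive Lagrangian sublattices transverse to $P_\R$ are
\[
\{(a,(X+T)a):a\in\Z^r,\ Ta\in\Z^r\},\qquad T\in\Sym_r(\Q).
\]
Such a lattice has covolume $\den(T)\,D\,|\det(X+T+iM^{-1})|$, where $\den(T)$ is the index of $\{a:Ta\in\Z^r\}$ in $\Z^r$. Summing over $T$ and unfolding, we bound the integral by a constant times
\[
D^{-s}\sum_{T\in\Sym_r(\Q/\Z)}\den(T)^{-s}\int_{\Sym_r(\R)}|\det(X+iM^{-1})|^{-s}\,dX .
\]
For $M=\mathrm{Id}$ this is finite, because the Siegel Eisenstein series of weight $s>r+1$ converges absolutely and locally uniformly \cite{Kl}. The substitution $X=M^{-1/2}X'M^{-1/2}$ shows that in general it equals $D^{s-r-1}$ times its value at $M=\mathrm{Id}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:count}}
After multiplying $P$ by a fixed integer, we may assume that $V_\Z$ is the lattice spanned by the Witt basis. An embedding $\phi$ is then a tuple of linear forms $a_i,b_i,x_j\in P^\vee$ such that
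\begin{equation}\label{e:gram}
\sum_i(a_i\,{}^tb_i+b_i\,{}^ta_i)+\sum_jc_j\,x_j\,{}^tx_j=M .
\end{equation}
The \emph{type} of $\phi$ is the sequence of ranks $r_i=\operatorname{rank}(a_1,\dots,a_i)$. There are finitely many types, and we fix one. For $1\leq t\leq r$, put $\lambda'_t=\lambda_i$, where $i$ is the least index with $r_i\geq t$, and put $\lambda'_t=1$ if there is no such index. Define
\[
\varpi=\prod_{i=1}^k\prod_{t>r_i}\frac{\lambda_i}{\lambda'_t}=\prod_{i=1}^k\prod_{t=1}^r\min\Big(1,\frac{\lambda_i}{\lambda'_t}\Big).
\]
Let $\mathcal T$ be the set of thin embeddings of this type. Let $\mathcal B$ be the set of embeddings of this type which satisfy only condition (a), with a sufficiently large constant $C'$. We shall prove that
\[
\#\mathcal T\ll\varpi\,\#\mathcal B\ll D^{m-r-1}.
\]

\subsubsection*{Step 1: spreading by unipotent elements}
Let $\mathcal N$ be the group of isometries of $V_\Z$ which preserve the flag $E_1\subset\dots\subset E_k\subset E_k^\perp$ and act trivially on its graded pieces. It preserves types. Let $V_i$ be the orthogonal complement in $V_\Z$ of the first $i$ hyperbolic pairs. For $\gamma\in\mathcal N$, define $w_i\in V_i$ by
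\[
\gamma^{-1}f_i\equiv f_i+w_i\pmod{E_i}.
\]
The action of $\gamma^{-1}$ on $E_{i-1}^\perp/E_{i-1}$ is determined by $w_i$ and by its action on $E_i^\perp/E_i$. So the $w_i$ determine $\gamma$. Every tuple $(w_i)$ occurs: take $\gamma^{-1}=\tau_1\cdots\tau_k$, where $\tau_i$ is the Eichler transformation
\[
\tau_i(x)=x+B(x,e_i)w_i-B(x,w_i)e_i-\tfrac12B(w_i,w_i)B(x,e_i)e_i .
\]
These formulas show that $\gamma^{\pm1}$ is bounded for $\|\cdot\|_\lambda$ if and only if $\|w_i\|_\lambda\ll1/\lambda_i$ for all $i$. Let $\mathcal G\subset\mathcal N$ be defined by the inequalities $\|w_i\|_\lambda\leq1/\lambda_i$. The covolume of $V_i$ for $\|\cdot\|_\lambda$ is independent of $\lambda$, so Minkowski's theorem gives $\#\mathcal G\gg\prod_i\lambda_i^{-\dim V_i}$.

The action defines a map $\mathcal G\times\mathcal T\to\mathcal B$. Its fibre through $(\gamma_0,\phi)$ injects, by $(\gamma_1,\phi_1)\mapsto\gamma_1^{-1}\gamma_0$, into the set of bounded $\gamma\in\mathcal N$ with $\gamma\phi\in\mathcal T$. It is enough to show that this set has $O(\varpi\,\#\mathcal G)$ elements.

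Choose a $B$-orthonormal basis $v_1,\dots,v_r$ of $\phi(P_\R)$ such that $v_t\in E_i^\perp$ whenever $t>r_i$. Condition (b) gives $|v_t|\leq C/\lambda'_t$ and $|\gamma v_t|\leq C/\lambda'_t$. For $t>r_i$, we have $B(\gamma v_t,f_i)=B(v_t,f_i)+B(v_t,w_i)$. So $w_i$ lies in a convex body of the form
\[
\|w\|_\lambda\ll1/\lambda_i,\qquad|B(v_t,w)|\ll1/\lambda'_t\quad(t>r_i).
\]
This body contains a $|\cdot|$-ball of radius $\gg1$ in $V_{i,\R}$. Its number of lattice points is therefore bounded by a constant times its volume. The projections to $V_{i,\R}$ of the $v_t$ with $t>r_i$ are $B$-orthonormal and bounded for $\|\cdot\|_\lambda$. Hence the map $w\mapsto(B(v_t,w))_{t>r_i}$ is bounded for this norm and has a bounded right inverse. The volume is thus $\ll\lambda_i^{-\dim V_i}\prod_{t>r_i}\lambda_i/\lambda'_t$. Taking the product over $i$ proves that $\#\mathcal T\ll\varpi\,\#\mathcal B$.

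\subsubsection*{Step 2: the circle method}
Let $\phi\in\mathcal B$ and let $\xi\in P_\R$ be a unit vector. By \eqref{e:gram} and (a),
\[
1\ll\sum_i|a_i(\xi)|/\lambda_i+\sum_j|x_j(\xi)| .
\]
So, in orthonormal coordinates on $P_\R^\vee$, the tuple $(a_i/\lambda_i,x_j)$ lies in a fixed compact set of spanning tuples. Cover this set by finitely many products $\mathcal U\times\prod_j\{\varphi_j\geq1\}$. Here $\mathcal U$ is a bounded set of tuples $(a_i/\lambda_i)$, each $\varphi_j\geq0$ is smooth and supported in a ball $\mathcal U_j$, and all the tuples of $\mathcal U\times\prod_j\mathcal U_j$ are spanning. It is enough to treat one such product. Let $\varphi\geq0$ be a Schwartz function, at least $1$ on the ball of radius $C'$, whose Fourier transform is supported in the unit ball.

Write $\mathbf e(x)=e^{2\pi ix}$. We detect \eqref{e:gram} by averaging the characters $\mathbf e(\frac12\tr(X\,\cdot\,))$ over $X\in\Sym_r(\R/2\Z)$. The contribution to $\#\mathcal B$ is at most the average of $\Sigma(X)\prod_j|\Sigma_j(X)|$, where
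\[
\Sigma(X)=\sum_{(a_i)}\prod_i\Big|\sum_{b\in P^\vee}\varphi(\lambda_ib)\,\mathbf e({}^tbXa_i)\Big|,\qquad\Sigma_j(X)=\sum_{x\in P^\vee}\varphi_j(x)\,\mathbf e\big(\tfrac12c_j\,{}^txXx\big).
\]
The first sum runs over the tuples $(a_i)$ of the given type with $(a_i/\lambda_i)\in\mathcal U$.

By Poisson summation, the $i$-th factor in $\Sigma(X)$ is
\[
\ll D\lambda_i^{-r}\,\#\{n\in P:|Xa_i+n|\leq\lambda_i\}.
\]
Each such $n$ gives a vector $(a_i,Xa_i+n)\in\Lambda_X$ of length $\ll\lambda_i$. Suppose that $\Sigma(X)\neq0$. Since $a_1,\dots,a_i$ have rank $r_i$, we find that $\mu_t\ll\lambda'_t$ for all $t$. By \eqref{e:balls},
\begin{equation}\label{e:hyperbolic}
\varpi\,\Sigma(X)\ll\prod_iD\lambda_i^{-r}\prod_t\max\Big(1,\frac{\lambda_i}{\mu_t}\Big)\min\Big(1,\frac{\lambda_i}{\mu_t}\Big)=\big(DA(X)\big)^k .
\end{equation}

Now expand $|\Sigma_j(X)|^2$ as a sum over pairs $(x,x')$, and fix their sum $a'=x+x'\in2\mathcal U_j$. The phase becomes linear in $x$, with frequency $c_jXa'$. Poisson summation gives, for every $N$,
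\[
|\Sigma_j(X)|^2\ll_ND\sum_z(1+|z|)^{-N},
\]
where $z$ runs over the vectors of $\Lambda_X$ whose first component lies in $2c_j\mathcal U_j$. Suppose that $\Sigma(X)\neq0$ and that $\rho(X)$ exceeds a large constant. Then there is an index $j$ for which all these vectors have length at least $\rho(X)$. Otherwise, the choice of $\mathcal U$ and of the $\mathcal U_j$ would provide vectors of length less than $\rho(X)$ whose first components span $P_\R^\vee$. By \eqref{e:balls}, we conclude that whenever $\Sigma(X)\neq0$,
\[
\prod_j|\Sigma_j(X)|\ll\big(DA(X)\big)^{m/2-k}\rho(X)^{-rm}.
\]
We combine this with \eqref{e:hyperbolic} and apply Lemma~\ref{l:eisenstein} with $s=m/2>r+1$:
\[
\varpi\,\#\mathcal B\ll D^{m/2}\int A(X)^{m/2}\rho(X)^{-rm}\,dX\ll D^{m-r-1}.
\]
This proves Proposition~\ref{p:count}.\qed

\subsection{The volume of a closed orbit}
In case (B), $G/H$ is the space of positive definite $r$-planes. We need to compare the bound of Proposition~\ref{p:count} with the volume of a single orbit. This is a standard Tamagawa computation, as in \cite{BR}.

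\begin{lemma}\label{l:volume}
Let $R$ be a plane which defines a closed $H$-orbit $\cO_R$ of finite volume. Then $R$ is rational, and $\Vol(\cO_R)\gg D^{m-r-1}$, where $D$ is the covolume of $R\cap V_\Z$.
\end{lemma}

\begin{proof}
The Zariski closure of the stabilizer of $R$ in $\Gamma$ is a $\Q$-group. It contains $\SO(R^\perp)$ by Borel's density theorem. Its only irreducible subrepresentation of $V_\C$ of dimension greater than $m/2$ is $R^\perp_\C$. So $R$ is rational.

Let $\underline v$ be a basis of $R\cap V_\Z$, with Gram matrix $M$. Put $\mathbf G=\Spin(V)$ and $\mathbf H=\Spin(R^\perp)$. Give $\mathbf G$ a fixed gauge form, give the variety $\mathbf G\underline v$ of tuples with Gram matrix $M$ the form $d\underline v/dM$, and give $\mathbf H$ the quotient form. For a prime $\ell$, let $K_\ell\subset\mathbf G(\Q_\ell)$ be the stabilizer of $V_{\Z_\ell}$. The group $\mathbf H$ has Tamagawa number $1$ and satisfies strong approximation \cite{PR}. So the covolume of $\mathbf H(\Z)$ is $\prod_\ell\vol(K_\ell\underline v)/\vol(K_\ell)$. Under $\underline v\mapsto\underline vM^{-1/2}$, the form $d\underline v/dM$ becomes $D^{m-r-1}$ times a fixed form on the space of orthonormal tuples. The order of the isometry group of $R\cap V_\Z$ is bounded in terms of $r$. It follows that
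\[
\Vol(\cO_R)\asymp D^{m-r-1}\prod_\ell\vol(K_\ell\underline v).
\]

The primitive tuples in $V_{\Z_\ell}^r$ form a compact set. Along this set, the Gram map is a submersion and the orbit maps are submersions onto its fibres. So, for each $\ell$, the volume $\vol(K_\ell\underline v)$ is bounded below independently of $\underline v$.

Suppose that $\ell\nmid2\det V_\Z$. By Witt's theorem, the orthogonal group of $V_{\Z_\ell}$ is transitive on primitive tuples with Gram matrix $M$. So is $K_\ell$, since $\underline v^\perp$ contains a unimodular sublattice of rank at least $m-2r\geq4$. Modulo $\ell$, once independent vectors $v_1,\dots,v_{t-1}$ are chosen, $v_t$ lies on a quadric in an affine space of dimension $m-t+1$. Its quadratic part has rank at least $m-2t+2\geq6$. This leaves $\ell^{m-t}(1+O(\ell^{-2}))$ choices of $v_t$ independent of the previous vectors. By Hensel's lemma, $\vol(K_\ell\underline v)=1+O(\ell^{-2})$. The product is therefore bounded below.
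\end{proof}

\section{Variations of Hodge structure of weight $2$}\label{s:weight2}

We now prove \eqref{e:upper} in case (B). If $q=1$, we are in case (A). If $\Phi$ is not generically immersive, there are no isolated intersections and $\Phi^*\theta=0$. Otherwise, for $q\geq2$, Carlson's bound \cite{Ca} gives $rq=\dim S\leq pq/2$. We may therefore assume \eqref{e:range}.

Let $R$ be a positive definite $r$-plane. A $B$-orthonormal basis of $R$ defines a holomorphic section $\sigma_R$ of the rank $d$ bundle $(\mathcal V/\mathcal F^1\mathcal V)^r$ on $\widetilde S$. Its zero scheme is $\Phi^{-1}(\D_R)$, and its Hodge norm does not depend on the basis. We put
\[
u_R=\log\big(h^2\|\sigma_R\|^2\big).
\]
For a real vector $w$, the Hodge norm satisfies
\begin{equation}\label{e:norm}
\|w\|^2=B(w,w)+4\|w^{0,2}\|^2 .
\end{equation}

\subsection{Hodge classes near the boundary}
A neighbourhood of the boundary is covered by finitely many small charts with coordinates $t_1,\dots,t_d$, in which the boundary is $t_1\cdots t_n=0$. We write $t_j=e^{2\pi iz_j}$ for $j\leq n$, and we omit the other coordinates from the notation. The local monodromies $e^{N_j}$ are unipotent because $\Gamma$ is neat. Put $N(z)=\sum z_jN_j$. For a tuple $y=(y_1,\dots,y_n)$ of large powers of $2$, put $y_*=\max y_j$ and
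\[
\Sigma_y=\{0\leq\re z_j<1,\ y_j\leq\im z_j<2y_j\}\subset\Pi_y=\{|\re z_j|\leq3y_j,\ y_j\leq\im z_j\leq2y_j\}.
\]
The boxes $\Pi_y$ have bounded Poincar\'e diameter, and $y_*\ll h\ll y_*^n$ on them. We use three facts, which hold uniformly for $z\in\Sigma_y$.

\begin{enumerate}
\item[(H1)] We have $\Phi(z)=e^{N(z)}\Psi(t)$ with $\Psi$ holomorphic at $t=0$. The filtration $\Psi(0)$ and the monodromy weight filtration $W_0\subset\dots\subset W_4$ form a mixed Hodge structure, with $N_jW_l\subset W_{l-2}$ and $W_3=W_0^\perp$ \cite{Sc,CKS}. In particular $N(z)^3=0$ and $\Psi(0)^1\cap W_{0,\C}=0$. As the chart is small, $|\xi|\ll|\xi\bmod W_0|$ for all $\xi\in\Psi(t)^1$.

\item[(H2)] The Hodge norm satisfies
\[
\|N_j\|_z\ll1/y_j,\qquad|w|\ll y_*\|w\|_z,\qquad|w\bmod W_0|\ll\sqrt{y_*}\,\|w\|_z .
\]
The first bound holds because $e^{\nu N_j}$ is bounded for $0\leq\nu\leq y_j$, by the distance decreasing property. For the others, order the variables so that $y_1\geq\dots\geq y_n\geq y_{n+1}=1$. By the norm estimates \cite[Theorem 5.21]{CKS}, if $w$ has weight at most $2+l_j$ for $N_1+\dots+N_j$ for each $j$, then $\|w\|_z^2\ll\prod(y_j/y_{j+1})^{l_j}|w|^2$. We may always take $l_j=2$. If $w\in W_3$ we may take $l_j=1$, since all the products $N_iN_j$ kill $W_3$. The stated bounds follow by duality.

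\item[(H3)] The images of the sets $\Sigma_y$ lie in finitely many Siegel sets \cite[Theorem 1.5]{BKT}; see \cite{BGST} for the orthogonal group. Explicitly, for one of finitely many Witt bases, $\|w\|_z=\|g^{-1}w\|_\lambda$. Here $\lambda_1\ll\dots\ll\lambda_k\ll1$, and $g$ lies in a fixed compact set of isometries of $V_\R$ preserving each $E_i$. (If $m=2k$, one may have to exchange $e_k$ and $f_k$.)
\end{enumerate}

The next lemma says that a plane which is almost Hodge is thin, and that it stays thin under a long sequence of monodromy translations. For an integer $0\leq\nu\leq\sqrt{y_*}$, let $k_\nu(z)\in\Z^n$ be the vector with coordinates $\lfloor\nu\im z_j/y_*\rfloor$.

\begin{lemma}\label{l:thin}
There is a constant $C$ with the following property. Let $z\in\Sigma_y$, let $\gamma=e^{N(k_\nu(z))}$, and suppose that $u_R(z)\leq0$. Then $\gamma R$ is $(\lambda,C)$-thin, for one of the Witt bases of {\rm(H3)} and a non-decreasing sequence $\lambda$ of powers of $2$ with $1/y_*\ll\lambda_i\leq1$.
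\end{lemma}

\begin{proof}
Take $\lambda$ and $g$ as in (H3). Since $g$ is bounded and triangular, $\|\cdot\|_z\asymp\|\cdot\|_\lambda$. By (H2), $\lambda_i\gg1/y_*$. We prove (a) and (b) for this $\lambda$; replacing it by a comparable sequence of the required form only changes $C$.

Let $w\in R$ with $B(w,w)=1$. By assumption $\|w^{0,2}\|_z\leq1/h\ll1/y_*$, so $\|w\|_z\ll1$ by \eqref{e:norm}. The element $\gamma$ is bounded for $\|\cdot\|_z$ by (H2). This gives (a).

We next prove (b) for $R$ itself. Suppose that $w\in E_i^\perp$, and let $a_j,b_j$ be the coordinates of $g^{-1}w$. By \eqref{e:norm},
\[
\sum_j(\lambda_jb_j-a_j/\lambda_j)^2\leq\|w\|_z^2-B(w,w)\ll y_*^{-2}.
\]
For $j\leq i$ we have $a_j=0$, and hence $|b_j|\ll1$. The other coordinates are $\ll1/\lambda_{i+1}$ because $\|w\|_z\ll1$. Thus $|w|\ll1/\lambda_{i+1}$.

We now claim that
\begin{equation}\label{e:translate}
|\gamma w|\ll1+|w| .
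\end{equation}
Write $w=w'+w''$, where $w'$ is the component of type $(1,1)$ at $z$. Then $\|w''\|_z\ll1/y_*$, so $|w''|$ and $|\gamma w''|$ are bounded by (H2). The vector $\xi=e^{-N(z)}w'$ lies in $\Psi(t)^1$ and has bounded Hodge norm at $z$. By (H1) and (H2), $|\xi|\ll\sqrt{y_*}$. Put $N=N(\im z)$. The imaginary part of $e^{N(\re z)}\xi=e^{-iN}w'$ is $-Nw'$, so $|Nw'|\ll\sqrt{y_*}$. Also $|N^2w'|\ll y_*$ by (H2). Since $\nu\leq\sqrt{y_*}$, we get
\[
e^{\nu N/y_*}w'=w'+\frac\nu{y_*}Nw'+\frac{\nu^2}{2y_*^2}N^2w'=w'+O(1).
\]
The element $\gamma e^{-\nu N/y_*}$ is bounded for $|\cdot|$, and \eqref{e:translate} follows.

Finally, suppose that $\gamma w\in E_i^\perp$. The vectors $\gamma e_j$ lie in a fixed lattice and satisfy $\|\gamma e_j\|_\lambda\ll\lambda_j$. A vector of this lattice outside $E_i$ has norm $\gg\lambda_{i+1}$. So there is a constant $\epsilon>0$ such that $\lambda_j<\epsilon\lambda_{i+1}$ implies $\gamma e_j\in E_i$, and hence $B(w,e_j)=0$. Thus $w\in E_{i'}^\perp$ for an index $i'$ with $\lambda_{i'+1}\gg\lambda_{i+1}$. Condition (b) for $R$ and \eqref{e:translate} give $|\gamma w|\ll1/\lambda_{i+1}$.
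\end{proof}

\subsection{A uniform estimate at infinity}
The curvature of the Hodge metric and the form $dd^c\log h$ are bounded. So there is a multiple $\omega$ of $\omega_P$ such that every $u_R$ is $\omega$-plurisubharmonic, or identically $-\infty$. Fix a smooth convex function $\vartheta$ which is constant on $(-\infty,-1]$ and equal to the identity on $[0,\infty)$. For $T\geq0$, put
\[
u_{R,T}=\vartheta(u_R+T)-T,\qquad\alpha_{R,T}=\omega+dd^cu_{R,T}\geq0 .
\]
The functions $u_{R,T}$ are smooth, agree with $u_R$ where $u_R\geq-T$, and decrease to $u_R$ as $T\to\infty$. Let $\alpha_{R,\infty}$ be the form $\omega+dd^cu_R$ on $\{\sigma_R\neq0\}$, extended by zero.

These objects descend to the covering space $\cZ=\pi_1(S)\backslash(\widetilde S\times\Xi)$ of $S$, where we drop the index $R$. Put $\cZ_0=\{u\leq0\}\subset\cZ$. The map $\cZ_0\to S$ is proper, by \eqref{e:norm} and the discreteness of $\Xi$.

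\begin{proposition}\label{p:tail}
For each $T\geq0$ and all large $Y$,
\[
\int_{\cZ_0\cap\{h\geq Y\}}(\omega+\alpha_0+\alpha_T)^d\ll_Ta\,Y^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Put $\beta_R=\omega+\alpha_{R,0}+\alpha_{R,T}$, and let
\[
I_y=\sum_{R\in\Xi}\int_{\Sigma_y\cap\{u_R\leq0\}}\beta_R^d .
\]
Let $\Xi_y$ be the set of planes $\gamma R$ as in Lemma~\ref{l:thin}, with $R\in\Xi$. For fixed $z$, the vectors $k_\nu(z)$ are distinct, because one of the $\im z_j$ is at least $y_*$. So $(z,\nu)\mapsto z+k_\nu(z)$ is an injective map into $\Pi_y$, which is piecewise an integral translation. Since $\Xi$ is invariant under monodromy,
\[
\sqrt{y_*}\,I_y\leq\sum_{R\in\Xi_y}\int_{\Pi_y}\beta_R^d .
\]

Let $R\in\Xi_y$. Then $\|\sigma_R\|\leq1$ at some point of $\Pi_y$. By \eqref{e:norm} and the distance decreasing property, $\|\sigma_R\|\ll1$ on a slightly larger box. On that box, $|u_{R,0}|+|u_{R,T}|\ll_T\log y_*$. In the coordinates $z_j/y_j$ the boxes are fixed, and $\omega$ is bounded by a multiple of the Euclidean form. The Chern--Levine--Nirenberg inequality \cite[Chapter III]{De} then gives $\int_{\Pi_y}\beta_R^d\ll_T(\log y_*)^d$.

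There are $O((\log y_*)^m)$ possible choices of Witt basis and of $\lambda$ in Lemma~\ref{l:thin}. Within one $\Gamma$-orbit of $\Xi$, the lattices $R\cap V_\Z$ are isometric. By Proposition~\ref{p:count} and Lemma~\ref{l:volume}, the number of $(\lambda,C)$-thin planes in this orbit is $O(\Vol(\cO_R))$. Summing over the orbits gives $\#\Xi_y\ll a(\log y_*)^m$. Hence
\[
I_y\ll_Ta\,y_*^{-1/2}(\log y_*)^{d+m}.
\]
It remains to sum over the charts and over the tuples $y$ with $y_*\gg Y^{1/d}$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{l:jensen}
We have
\[
\mu_{S,\cO}(1)+\int_{\cZ_0}\alpha_\infty^d\leq\int_{\cZ_0}\alpha_0^d<\infty .
\]
\end{lemma}

\begin{proof}
The function $u_T-u_0$ is bounded and supported in $\cZ_0$. By Stokes' formula,
\[
\int_\cZ\chi_Y(\alpha_T^d-\alpha_0^d)=\int_\cZ(u_T-u_0)\,dd^c\chi_Y\wedge\sum_{j=0}^{d-1}\alpha_T^j\wedge\alpha_0^{d-1-j}.
\]
The form $dd^c\chi_Y$ lies between two fixed multiples of $\omega$ and is supported in $\{h\geq Y\}$. By Proposition~\ref{p:tail}, the right-hand side tends to $0$ as $Y\to\infty$. So $\int_{\cZ_0}\alpha_T^d$ is finite and independent of $T$.

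Now let $T\to\infty$. On a compact subset of $\{\sigma\neq0\}$ we eventually have $\alpha_T=\alpha_\infty$. Near an isolated zero of $\sigma$, the measures $\alpha_T^d$ converge weakly to the Monge--Amp\`ere measure $(\omega+dd^cu)^d$, whose mass at that point is the multiplicity of the zero \cite[Chapter III]{De}. The lemma follows by positivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} in case {\rm(B)}]
For $0<\delta<1$, put
\[
\psi_R=\alpha_{R,0}^d-\eta\big(h\|\sigma_R\|/\delta\big)\,\alpha_{R,\infty}^d .
\]
This form is smooth in $(s,R)$ and vanishes where $u_R>0$. By Lemma~\ref{l:jensen} and Proposition~\ref{p:tail},
\[
\frac1a\,\mu_{S,\cO}(1)\leq\int_S\chi_Y\,\frac1a\sum_{R\in\Xi}\psi_R+O(Y^{-\kappa}).
\]
A point of $\{h\leq2Y\}$ has a lift $s$ with $\Phi(s)=gK$ and $\|g\|\ll Y^c$. The function $R\mapsto(\psi_{gR}/\omega^d)(s)$ is supported in a fixed compact set and has Lipschitz norm $\ll(Y/\delta)^c$. Applying Lemma~\ref{l:transfer} at each point, we obtain
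\begin{equation}\label{e:average}
\frac1a\,\mu_{S,\cO}(1)\leq\int_S\chi_Y\int_{G/H}\psi_R\,dR+O\big(Y^{-\kappa}+(Y/\delta)^c\Delta\big).
\end{equation}

We evaluate the main term using two estimates, both uniform in $s$. First, the planes contained in $V^{1,1}_s$ form a compact submanifold of $G/H$ of real codimension $2d$. By homogeneity,
\begin{equation}\label{e:tube}
\vol\{R:\|\sigma_R(s)\|\leq\epsilon\}\ll\epsilon^{2d}\qquad(\epsilon\leq1).
\end{equation}
Second, the covariant derivative of $\sigma_R$ is bounded on $\{u_R\leq0\}$. There, $dd^c\log\|\sigma_R\|^2$ is the sum of a bounded form and of a form of rank at most $d-1$ and of size $O(\|\sigma_R\|^{-2})$. Hence, on $\{u_R\leq0\}$,
\begin{equation}\label{e:size}
|\alpha_{R,0}|+|\alpha_{R,\infty}|\ll\|\sigma_R\|^{-2},\qquad|\alpha_{R,\infty}^d|\ll\|\sigma_R\|^{2-2d}.
\end{equation}
By \eqref{e:tube} and \eqref{e:size}, replacing $\psi_R$ by $\alpha_{R,0}^d-\alpha_{R,\infty}^d$ in \eqref{e:average} costs $O(\delta^2)$.

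By Sard's theorem, $\sigma_R$ is transverse to the zero section for almost every $R$. The Poincar\'e--Lelong formula in codimension $d$ then reads
\[
\alpha_{R,0}^d-\alpha_{R,\infty}^d=[\sigma_R=0]+dd^c\zeta_R,\qquad\zeta_R=(u_{R,0}-u_R)\sum_{j=0}^{d-1}\alpha_{R,0}^j\wedge\alpha_{R,\infty}^{d-1-j}.
\]
The form $\zeta_R$ is supported in $\{u_R\leq0\}$, where $0\leq u_{R,0}-u_R\leq-\log\|\sigma_R\|^2$. By \eqref{e:tube} and \eqref{e:size}, the integral $\zeta=\int\zeta_R\,dR$ converges absolutely and defines a bounded form on $S$. By \eqref{e:crofton}, $\int[\sigma_R=0]\,dR=\Phi^*\theta$. Therefore
\[
\int_S\chi_Y\int_{G/H}(\alpha_{R,0}^d-\alpha_{R,\infty}^d)\,dR=\int_S\chi_Y\,\Phi^*\theta+\int_S\zeta\wedge dd^c\chi_Y=\int_S\Phi^*\theta+O(Y^{-1/2}).
\]
In \eqref{e:average}, take $\delta=1/Y$, and take for $Y$ a large constant times a small negative power of $\Delta$. This proves \eqref{e:upper}, and Corollary~\ref{c:reduction} completes the proof.
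\end{proof}

\section{Applications}\label{s:appl}

We finally derive the consequences stated in the introduction.

\subsection{Refined Noether--Lefschetz loci}

\begin{proof}[Proof of Theorem~\ref{t:NL}]
Both $N(M)$ and the integral are multiplied by the degree under a finite \'etale cover of $S$. So we may assume that the monodromy lies in $G$. We have
\[
\mu^{\rm tr}_{S,\cO_M}(1)\leq N(M)\leq\mu_{S,\cO_M}(1).
\]
By \cite[Theorem 6.8]{TT} and its proof, the orbits attached to primitive tuples with intersection matrix $M_n$ equidistribute when the minimum of $M_n$ tends to infinity. These are orbits of the pointwise stabilizer of a plane. Averaging over the compact factor of $H$ shows that $\Delta(\cO_{M_n})\to0$. By \cite[Theorem 5.21]{TT}, $\Phi^*\theta=c_0\,c_q(\mathcal F^2\mathcal V)^r$, where $c_0$ is the volume of the compact dual of $G/H$. The first assertion is now Theorem~\ref{main} with $f=1$.

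If $q\geq2$ and $N(M)\neq0$, then \eqref{e:range} holds. In this range $\Vol(\cO_M)\ll(\det M)^{(m-r-1)/2}$ by \cite[Lemma 6.7]{TT}. The second assertion follows from Theorem~\ref{main} and the bound $\Delta\leq2$.
\end{proof}

\subsection{Degrees of Hodge loci}

\begin{proof}[Proof of Corollary~\ref{c:degree}]
The loci in question are algebraic, by \cite{Bo} in case (A) and by \cite{CDK} in case (B). Let $S'$ be the intersection of $S$ with a very general linear subspace of codimension $e$. It is smooth of dimension $d$. For every $n$, it meets the components of codimension $d$ transversally at general points, and it meets the larger components in sets without isolated points. So $\deg_S(\cO_n)=\mu_{S',\cO_n}(1)$. By Theorem~\ref{main}, the limit exists and equals $\int_{S'}\Phi^*\theta$. This holds for almost every linear subspace, and Crofton's formula identifies the average of these integrals with $\int_S\Phi^*\theta\wedge\omega_{FS}^e$.
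\end{proof}

\subsection{Hecke translates}

\begin{proof}[Proof of Corollary~\ref{c:hecke}]
We apply case (A) to the diagonal subgroup of $G\times G$ and to $S=S_1\times S_2$. The correspondence $T$ comes from a closed orbit $\cO_T$. For every invariant form $\beta$ on $X\times X$, formula \eqref{e:volume} gives
\[
a(\cO_T)\int_{X\times X}\theta\wedge\beta=\int_T\beta=\deg T\int_{\text{diagonal}}\beta .
\]
Invariant forms on $\D$ have even degree and satisfy Poincar\'e duality. Hence the restriction of $a(\cO_T)\theta$ to $S_1\times S_2$ is $\deg T\sum_i\gamma_i\boxtimes\gamma_i^\vee$.

It remains to bound the discrepancy. By reduction theory, $\Gamma\backslash G$ can be partitioned into $O(\epsilon^{-c})$ sets of diameter at most $\epsilon$ and one set of measure at most $\epsilon$. On a product of two of these sets, the probability measure of $\cO_T$ and the Haar probability measure differ by at most $\|T\|_0$. Both measures have Haar marginals. So $\Delta(\cO_T)\ll\epsilon+\epsilon^{-2c}\|T\|_0$, and we take for $\epsilon$ a small power of $\|T\|_0$.
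\end{proof}

\begin{thebibliography}{BBDU}

\bibitem[BB]{BB} W. L. Baily and A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. \textbf{84} (1966).

\bibitem[BBDU]{BBDU} G. Baldi, G. Binyamini, C. Daw and D. Urbanik, \emph{On the likelihood of likely intersections}, arXiv:2612.07478.

\bibitem[BGST]{BGST} B. Bakker, T. W. Grimm, C. Schnell and J. Tsimerman, \emph{Finiteness for self-dual classes in integral variations of Hodge structure}, \'Epijournal G\'eom. Alg\'ebrique (2023), arXiv:2112.06995.

\bibitem[BKT]{BKT} B. Bakker, B. Klingler and J. Tsimerman, \emph{Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. \textbf{33} (2020); erratum, \textbf{36} (2023).

\bibitem[BKU]{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024).

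\bibitem[Bo]{Bo} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972).

\bibitem[BR]{BR} M. Borovoi and Z. Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. \textbf{119} (1995).

\bibitem[Ca]{Ca} J. A. Carlson, \emph{Bounds on the dimension of variations of Hodge structure}, Trans. Amer. Math. Soc. \textbf{294} (1986).

\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

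\bibitem[DNT]{DNT} T.-C. Dinh, V.-A. Nguy\^en and T. T. Truong, \emph{Equidistribution for meromorphic maps with dominant topological degree}, Indiana Univ. Math. J. \textbf{64} (2015).

\bibitem[EGT]{EGT} P. Engel, F. Greer and S. Tayou, \emph{Mixed mock modularity of special divisors}, arXiv:2301.05982.

\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. \textbf{177} (2009).

\bibitem[FM]{FM} J. Funke and J. Millson, \emph{Boundary behaviour of special cohomology classes arising from the Weil representation}, J. Inst. Math. Jussieu \textbf{12} (2013).

\bibitem[Ga]{Ga} L. E. Garc\'ia, \emph{Kudla--Millson forms and one-variable degenerations of Hodge structure}, arXiv:2301.08733.

\bibitem[Kl]{Kl} H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge University Press, 1990.

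\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Ta]{Ta} S. Tayou, \emph{On the equidistribution of some Hodge loci}, J. Reine Angew. Math. \textbf{762} (2020).

\bibitem[TT]{TT} S. Tayou and N. Tholozan, \emph{Equidistribution of Hodge loci II}, Compos. Math. \textbf{159} (2023). Statement numbers refer to the arXiv version.

\bibitem[Ur]{Ur} D. Urbanik, \emph{Degrees of Hodge loci}, arXiv:2412.08924.

\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965).

\end{thebibliography}

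\end{document}
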